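\documentclass[10pt,leqno]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newtheorem{statement}{}[section]
\newtheorem{theorem}[statement]{Theorem}
\newtheorem{lemma}[statement]{Lemma}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\D{\mathbb D}
\newcommand\Db{\overline{\mathbb D}}
\newcommand\Sph{\widehat{\mathbb C}}
\newcommand\Q{\mathcal Q}
\newcommand\F{\mathcal F}
\newcommand\eps{\varepsilon}
\newcommand\qed{\hfill $\square$}
\let\phi=\varphi

\title{\bf The inverse problem for the Nevanlinna counting function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} \emph{We characterize the Nevanlinna counting functions of analytic self-maps of the unit disk, and of all meromorphic functions in the disk, with no exceptional set of values. It follows that the Frostman exceptional sets of inner functions are exactly the $F_\sigma$ sets of capacity zero. The same method shows that the harmonic measure of any bounded domain of $\C^n$ is the pull-back measure of an analytic disk.}
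\medskip

\noindent{\bf Mathematics Subject Classification.} Primary: 30D35 -- Secondary: 30J05; 31A05; 32U05; 47B33
\medskip

\noindent{\bf Key-words.} Analytic disk -- Frostman shift -- inner function -- Jensen measure -- Nevanlinna counting function -- pull-back measure

\section{Introduction}

Two objects record how an analytic self-map $\phi$ of the unit disk $\D$ distributes its values. One is the pull-back measure $m_\phi$, the image of normalized arc length $m$ under the boundary function of $\phi$. The other is the Nevanlinna counting function
\[
N_\phi(w)=\sum_{\phi(z)=w}\log\frac1{|z|}\,,\qquad w\neq\phi(0),
\]
where preimages are counted with multiplicity. Both govern the composition operator $C_\phi$ on the Hardy space $H^2$ (see \cite{Shap}), and P.~Lef\`evre, D.~Li, H.~Queff\'elec and L.~Rodr\'{\i}guez-Piazza \cite{LLQR} proved that their sizes on Carleson windows are comparable. Behind this comparison lies a more basic question: which measures and which functions occur at all?
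\medskip

For measures, the question was raised by C.~Sundberg \cite{Sund}. He and C.~Bishop \cite{Bishop} disproved Rudin's orthogonality conjecture, and Bishop described the rotation-invariant pull-back measures. Very recently, X.~Fu, K.~Guo, D.~Li and Y.~Qiu \cite{FGLQ} constructed independent inner functions. Then X.~Fu, D.~Li and K.~Zhang \cite{FLZ} settled Sundberg's problem for Hardy functions: a third condition on the logarithmic potential has to be added to the two that he had proposed.
\medskip

The counting function carries finer information. The measure $m_\phi$ determines $N_\phi$ only outside a polar set, that is, a set of logarithmic capacity zero. This set consists of the deficient values, which are the main concern of value distribution theory. For example, all inner functions $\theta$ with $\theta(0)=0$ have the same pull-back measure, whereas
\[
N_\theta(w)=\log\frac1{|w|}-d_\theta(w),
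\]
where $d_\theta(w)$ is the mass of the singular measure of the Frostman shift $(w-\theta)/(1-\bar w\theta)$. O.~Frostman \cite{Frost} showed in 1935 that the \emph{exceptional set} $\{d_\theta>0\}$, on which the shift is not a Blaschke product, is polar. Covering maps show that every closed polar set occurs. R.~McLaughlin and G.~Piranian \cite{MP} proved in 1976 that the exceptional set is an $F_\sigma$. As far as we know, it has remained open whether every polar $F_\sigma$ set occurs (see the survey \cite{Ross}).

For meromorphic functions in the plane, prescribing the deficiencies is Nevanlinna's inverse problem, solved by D.~Drasin \cite{Drasin}. In the disk one can ask to prescribe the whole function $N_\phi$, at every point. We solve this problem: the classical restrictions are the only ones. Write ``q.e.'' for ``outside a polar set'', and put $G_a(w)=\log|(1-\bar aw)/(a-w)|$.

\begin{theorem}\label{self}
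Let $a\in\D$. A function $N\colon\D\setminus\{a\}\to[0,\infty)$ is the counting function of a non-constant analytic self-map $\phi$ of $\D$ with $\phi(0)=a$ if and only if:

{\rm (i)} $N$ is lower semicontinuous;

{\rm (ii)} $N$ agrees q.e. with a subharmonic function on $\D\setminus\{a\}$;

{\rm (iii)} $G_a-N$ is non-negative and bounded.
\end{theorem}

This is a special case of a statement which requires no growth assumption. Let $[z,w]$ be the chordal distance on the Riemann sphere $\Sph$.

\begin{theorem}\label{mero}
Let $a\in\Sph$. A function $N\colon\Sph\setminus\{a\}\to[0,+\infty]$ is the counting function of a non-constant meromorphic function $\phi$ in $\D$ with $\phi(0)=a$ if and only if:

{\rm (i)} $N$ is lower semicontinuous and $N(w)+\log[a,w]$ is bounded below;

{\rm (ii)} either $N=+\infty$ q.e., or $N$ agrees q.e. with a subharmonic function on $\Sph\setminus\{a\}$ and $N(w)+\log[a,w]$ is bounded above.
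\end{theorem}

For inner functions we obtain all possible functions $d_\theta$ (Theorem~\ref{defect}), and in particular the converse of the theorems of Frostman and of McLaughlin and Piranian.

\begin{theorem}\label{frost}
Let $F\subseteq E\subseteq\D$. There is a non-constant inner function $\theta$ with exceptional set $E$ and with $\theta(\D)=\D\setminus F$ if and only if $E$ is a polar $F_\sigma$ set and $F$ is closed in $\D$.
\end{theorem}

The construction uses no uniformization, so it also applies in several variables. There, E.~Poletsky \cite{Pol} and S.~Bu and W.~Schachermayer \cite{BS} proved that Jensen measures are weak limits of pull-back measures, and the result of \cite{FGLQ} says that the Haar measure of $\T^2$ is itself a pull-back measure. Theorem~\ref{exact} gives a general sufficient condition for exact realization. It provides every bounded domain with a substitute for the covering map of a plane domain.

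\begin{theorem}\label{harm}
Let $\Omega$ be a bounded domain in $\C^n$ and $a\in\Omega$. There is a holomorphic map $f\colon\D\to\Omega$ with $f(0)=a$ such that $m_f$ is the harmonic measure of $\Omega$ at $a$, and $F\mapsto F\circ f$ is an isometry from $H^2(\Omega)$ into $H^2(\D)$.
\end{theorem}

Here ``harmonic'' refers to the Laplacian of $\R^{2n}$, and $\|F\|^2_{H^2(\Omega)}$ is the value at $a$ of the least harmonic majorant of $|F|^2$.
\medskip

The proof considers rational maps whose counting function stays strictly below $N$. We deform such a map near the unit circle until its counting function is \emph{uniformly} close to a given continuous minorant of $N$, and then apply Baire's theorem. Weak approximation would not be enough, since it does not see polar sets.

Several ingredients are borrowed. Approaching the solution from below goes back to \cite{Bishop} and \cite{Sund}. Taking the closure of the strict subsolutions is the Baire category method for differential inclusions (see \cite{DM}). Section~\ref{deform} adapts the arguments of \cite{Edgar}, \cite{BS} and \cite{Pol}. The results of \cite{FGLQ} and \cite{FLZ} are not used.

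\section{Notation}

We write $\T=\partial\D$ and $\nu(u)=\int u\,d\nu$. If a map $f$ on $\D$ has radial limits almost everywhere, $m_f$ denotes their distribution under $m$. Plurisubharmonic (psh) functions may be identically $-\infty$ on components of their domain.

For $x=(x_0,x_1)$ and $y=(y_0,y_1)$ in $\C^2\setminus\{0\}$, put
\[
\Pi x=\frac{x_1}{x_0}\in\Sph,\quad x\wedge y=x_0y_1-x_1y_0,\quad x^\perp=(-\bar x_1,\bar x_0),\quad [\Pi x,\Pi y]=\frac{|x\wedge y|}{|x|\,|y|}\,.
\]
Then $|x\wedge y|^2+|x^\perp\wedge y|^2=|x|^2|y|^2$. Let $\sigma$ be the normalized area of $\Sph$.

Let $\Q$ be the set of functions $q\not\equiv-\infty$ on $\Sph$ such that $\tilde q(y)=q(\Pi y)+\log|y|$ is psh on $\C^2\setminus\{0\}$. Equivalently, $q+\frac12\log(1+|w|^2)$ is subharmonic in each of the two standard charts. The set $\Q$ is convex, is stable under maxima and contains the constants. By the Riesz theorem, its elements are the functions
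\begin{equation}\label{riesz}
q=c+U^\nu,\qquad U^\nu(w)=\int\log[z,w]\,d\nu(z),
\end{equation}
where $c\in\R$ and $\nu$ is a probability measure. One has $\nu=\frac1{2\pi}\Delta q+\sigma$, the Laplacian being viewed as a measure, and $c=\frac12+\sigma(q)$.

We use three classical facts (see \cite{Rans}, Chapters 3 and 5).
\smallskip

(F1) The limit of an increasing sequence of subharmonic functions which is locally bounded above agrees q.e. with a subharmonic function (Brelot--Cartan).

(F2) A non-empty compact set $K\subseteq\Sph$ carries a probability measure $\lambda$ such that $U^\lambda$ is bounded if $K$ is not polar (Frostman), and $U^\lambda=-\infty$ on $K$ if $K$ is polar (Evans).

(F3) A countable union of compact polar sets is polar. Borel polar sets have zero area, and zero length on every circle.
\smallskip

For $q\in\Q$, $\delta>0$ and $|y|=1$, put
\[
S_\delta q(\Pi y)=\int_\T\tilde q(y+\delta\zeta y^\perp)\,dm(\zeta).
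\]
This is $\frac12\log(1+\delta^2)$ plus the mean of $q$ on a circle with center $\Pi y$ and chordal radius less than $\delta$. It decreases to $q$ as $\delta\downarrow0$. Since $\int_\T\log|\alpha+\zeta\beta|\,dm(\zeta)=\log\max(|\alpha|,|\beta|)$, we have
\begin{equation}\label{smooth}
\begin{gathered}
S_\delta(c+U^\nu)(w)=c+\int\kappa_\delta(z,w)\,d\nu(z),\\
\kappa_\delta(z,w)=\log\max\big([z,w],\,\delta[z^*,w]\big),
\end{gathered}
\end{equation}
where $z^*$ is the antipode of $z$. The kernel $\kappa_\delta$ is finite and continuous, and $\kappa_\delta(z,\cdot)\in\Q$. So $S_\delta q$ is a continuous real-valued element of $\Q$.
\medskip

Fix $a\in\Sph$ and a unit vector $x_a$ with $\Pi x_a=a$, and put $\ell(w)=\log[a,w]$. For a holomorphic map $f\colon\D\to\C^2$ with $f(0)=x_a$, define
\[
P_f(r,\Pi y)=\int_\T\log|f(r\zeta)\wedge y|\,dm(\zeta),\qquad |y|=1,\quad 0<r<1.
\]
This is non-decreasing in $r$. Suppose that $f$ has no zero in $r\Db$, and let $\phi=\Pi\circ f$. Jensen's formula and the definition of the chordal distance give the two sides of the first main theorem:
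\begin{align}
P_f(r,w)&=\ell(w)+\sum_{\phi(z)=w}\log^+\frac r{|z|}\qquad(w\ne a),\label{jensen}\\
P_f(r,w)&=T(r)+\int_\T\log[\phi(r\zeta),w]\,dm(\zeta),\label{fmt}
\end{align}
where $T(r)=\int_\T\log|f(r\zeta)|\,dm(\zeta)$ is the characteristic of $\phi$.

We call $f$ \emph{non-degenerate} if its components are linearly independent. This condition is open for locally uniform convergence, and
\begin{equation}\label{cont}
(f,r,w)\mapsto P_f(r,w)\ \text{ is finite and continuous for non-degenerate } f.
\end{equation}
Indeed, let $h_k\to h\not\equiv0$ be holomorphic functions and $r_k\to r$. By Hurwitz's theorem, on a disk slightly larger than $r\D$ we can write $h_k=e_k\prod_{i\le s}(z-z_{k,i})$, where the $z_{k,i}$ converge and the $e_k$ converge to a zero-free function. The mean of $\log|h_k|$ on $r_k\T$ equals $\log|e_k(0)|+\sum_i\log\max(r_k,|z_{k,i}|)$, which tends to the mean of $\log|h|$ on $r\T$.

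Every non-constant meromorphic $\phi$ with $\phi(0)=a$ is of the form $\Pi\circ f$, with $f$ zero-free and non-degenerate and $f(0)=x_a$. The quantities
\[
P_\phi=\lim_{r\to1}P_f(r,\cdot),\qquad T_\phi=\lim_{r\to1}T(r)
\]
do not depend on the choice of $f$, and $P_\phi=\ell+N_\phi$ on $\Sph\setminus\{a\}$. We work with $P_\phi$ because it is also defined at $a$.

\section{Necessity of the conditions}

The content of this section is classical (see \cite{Frost}, \cite{Nev}, \cite{ESS}). We give the short proof in our normalization.

\begin{theorem}\label{nec}
Let $\phi$ be meromorphic and non-constant in $\D$, with $\phi(0)=a$. Then $P=P_\phi$ has the following properties:

{\rm (A)} $P\colon\Sph\to(-\infty,+\infty]$ is lower semicontinuous and $P\ge\ell$;

{\rm (B)} $P=p$ q.e., where either $p\in\Q$ or $p\equiv+\infty$.

\noindent One has $p=T_\phi+U^{m_\phi}$ if $T_\phi<\infty$, and $p\equiv+\infty$ otherwise.
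\end{theorem}

\noindent{\bf Proof.} Property (A) follows from \eqref{jensen} and \eqref{cont}.

If $T_\phi<\infty$, then $P\le T_\phi$ by \eqref{fmt}, and (F1) gives $p\in\Q$. By (F3) and monotone convergence, $S_\delta P_f(r,\cdot)\to S_\delta p$ as $r\to1$. On the other hand, a function of bounded characteristic has radial limits almost everywhere. So \eqref{smooth} and \eqref{fmt} show that the same limit is $S_\delta(T_\phi+U^{m_\phi})$. Now let $\delta\to0$.

If $\{P<\infty\}$ is not polar, one of the compact sets $\{P\le j\}$ carries a probability measure $\lambda$ with $U^\lambda\ge-C$. Integrating \eqref{fmt} against $\lambda$ gives $T(r)\le j+C$, so that $T_\phi<\infty$. \qed
\medskip

\noindent{\bf Remark.} Properties (A) and (B) imply that $P$ is bounded below and that
\begin{equation}\label{Plep}
P\le p\quad\text{everywhere},
\end{equation}
because $P$ is lower semicontinuous, $p$ is upper semicontinuous, and they agree on a dense set. The same semicontinuity shows that the polar set $\{P<p\}$ is an $F_\sigma$.

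\section{Deforming an analytic disk near its boundary}\label{deform}

Let $V\subseteq\C^n$ be open. By a \emph{disk in $V$} we mean a polynomial map $f\colon\C\to\C^n$ with $f(\Db)\subseteq V$. If $\chi$ is a real continuous function on $V$, then $\hat\chi$ denotes its largest psh minorant.

We need a relative form of the theorem of Poletsky and Bu--Schachermayer, in which the new disks stay close to a given one.

\begin{theorem}\label{rel}
Let $f$ be a disk in $V$. Let $\F$ be a vector space of real continuous functions on $V$, of at most countable dimension, and let $L$ be a linear form on $\F$ such that
\begin{equation}\label{dom}
m_f(\hat\chi)\le L(\chi)\qquad\text{for all }\chi\in\F.
\end{equation}
Then there are disks $g_k$ in $V$ such that $g_k(0)=f(0)$, $g_k\to f$ locally uniformly in $\D$, and $m_{g_k}(\chi)\to L(\chi)$ for all $\chi\in\F$.
\end{theorem}

All our deformations are built from one operation.

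\begin{lemma}\label{spin}
Let $h$ be a disk in $V$, and let $b$ be a $\C^n$-valued Laurent polynomial with $h(z)+\Db\,b(z)\subseteq V$ for all $z\in\T$. For large $M$, the map $h+z^Mb$ is a disk in $V$ with value $h(0)$ at $0$. It tends to $h$ locally uniformly in $\D$ as $M\to\infty$.
\end{lemma}

\noindent{\bf Proof.} By compactness, the inclusion persists on an annulus $s\le|z|\le1$. For large $M$, the map $z^Mb$ is a polynomial vanishing at $0$. It tends to $0$ uniformly on compact subsets of $\D$, in particular on $s\Db$. \qed
\medskip

\noindent{\bf Proof of Theorem~\ref{rel}.} By a diagonal argument we may assume that $\dim\F<\infty$. A \emph{chain} is a sequence of maps
\[
F_0=f(z_0),\qquad F_k=F_{k-1}+z_k\,v_k(z_0,\dots,z_{k-1})\quad(1\le k\le d)
\]
of the variables $z_0,\dots,z_d\in\T$, where each $v_k\colon\T^k\to\C^n$ is continuous and
\begin{equation}\label{incl}
F_{k-1}+\Db\,v_k\subseteq V\quad\text{at every point of }\T^k.
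\end{equation}
It defines the linear form $\chi\mapsto\int\chi(F_d)$ on $\F$, the integral being taken for Haar measure. Let $\mathcal C$ be the closure of the set of these forms.
\smallskip

1) \emph{The conclusion holds for every $L\in\mathcal C$.} It suffices to treat the form of a chain. Since \eqref{incl} is an open condition, we may assume that the $v_k$ are trigonometric polynomials. Apply Lemma~\ref{spin} $d$ times, choosing $M_1,\dots,M_d$ successively large. Then $g(z)=F_d(z,z^{M_1},\dots,z^{M_d})$ is a disk in $V$ with $g(0)=f(0)$, as close to $f$ as we like on a given compact subset of $\D$. When $M_1$ and all the ratios $M_k/M_{k-1}$ tend to infinity, the distribution of $(z,z^{M_1},\dots,z^{M_d})$ tends weakly to Haar measure, as one checks on characters. Hence $m_g(\chi)\to\int\chi(F_d)$.
\smallskip

2) \emph{The set $\mathcal C$ is convex.} Take two chains, with coefficients $v_k'$ and $v_k''$. Adding zero steps, we may give them the same length $d$. Choose continuous functions $\eta_1,\dots,\eta_d\colon\T\to[0,1]$, supported in the open upper half-circle, such that $\eta_{k-1}=1$ on the support of $\eta_k$ and $m(\eta_d=1)>\frac12-\eps$. Form a new chain in the variables $z_0,\tau,z_1,\dots,z_d$, in which the coefficient of $\tau$ is $0$ and that of $z_k$ is
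\[
\eta_k(\tau)\,v_k'+\eta_k(-\tau)\,v_k''.
\]
If this coefficient is non-zero, all earlier steps of one of the two chains have been made in full. Thus \eqref{incl} holds, and the values stay in a compact subset of $V$ independent of $\eps$. As $\eps\to0$, the form of the new chain tends to the average of the two given forms. Being closed, $\mathcal C$ is convex.
\smallskip

3) \emph{The given form $L$ belongs to $\mathcal C$.} Let $\chi\in\F$. Following Edgar, put $\chi_0=\chi$ and
\[
\chi_{k+1}(x)=\inf\Big\{\int_\T\chi_k(x+\zeta v)\,dm(\zeta)\,;\ x+\Db\,v\subseteq V\Big\}.
\]
These functions decrease, and they are upper semicontinuous by Fatou's lemma. Their limit satisfies the sub-mean inequality and dominates every psh minorant of $\chi$, so it is $\hat\chi$.

Suppose that a chain satisfies $\int\chi_{k+1}(F_d)<\beta$, where $\beta\in\R$. We claim that it can be extended by one step so that $\int\chi_k(F_{d+1})<\beta$. Choose a continuous $\Psi>\chi_{k+1}\circ F_d$ on $\T^{d+1}$ with $\int\Psi<\beta$. By upper semicontinuity and compactness, there are a finite open cover $(O_i)$ of $\T^{d+1}$ and vectors $e_i$ such that, on $\overline{O_i}$,
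\[
F_d+\Db\,e_i\subseteq V\qquad\text{and}\qquad\int_\T\chi_k(F_d+\zeta e_i)\,dm(\zeta)<\Psi.
\]
Take continuous functions $\eta_i\colon\T^{d+1}\to[0,1]$ with disjoint supports, $\operatorname{supp}\eta_i\subseteq O_i$, whose sum is $1$ outside a set of measure less than $\eps$. Then $v_{d+1}=\sum\eta_ie_i$ satisfies \eqref{incl}, and $\int\chi_k(F_{d+1})\le\int\Psi+C\eps$. The constant $C$ does not depend on $\eps$, because $\chi_k$ is bounded above on the compact set $\bigcup_i(F_d(\overline{O_i})+\Db\,e_i)$. This proves the claim.

Let $\beta>L(\chi)$. By \eqref{dom} and monotone convergence, $m_f(\chi_k)<\beta$ for some $k$. Using the claim $k$ times, we get a chain with $\int\chi(F_k)<\beta$. Hence $\inf_{\Lambda\in\mathcal C}\Lambda(\chi)\le L(\chi)$ for every $\chi\in\F$, and the separation theorem gives $L\in\mathcal C$. \qed

\section{Prescribing the counting function}

We now establish the converse of Theorem~\ref{nec}.

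\begin{theorem}\label{suff}
Every function $P$ with properties {\rm (A)} and {\rm (B)} is equal, at every point of $\Sph$, to $P_\phi$ for some non-constant meromorphic function $\phi$ in $\D$ with $\phi(0)=a$.
\end{theorem}

Fix such a function $P$. The set $\Omega=\{P>\ell\}$ is open and contains $a$; it may be the whole sphere. Let $\Q_P$ be the set of all $q\in\Q$ such that
\[
q\ge\ell,\qquad q=\ell\ \text{ outside a compact subset of }\Omega,\qquad q<P\ \text{ on }\Omega.
\]
This set contains $\ell$ and is stable under maxima. Its elements satisfy $q\le P$ on $\Sph$. Our first lemma says that they reach $P$ even on the polar set where $P<p$.

\begin{lemma}\label{below}
{\rm a)} If $q\in\Q_P$, then $S_\delta q\in\Q_P$ for all small $\delta$.

{\rm b)} There is an increasing sequence of continuous real-valued functions $q_j\in\Q_P$ which tends to $P$ at every point.
\end{lemma}

\noindent{\bf Proof.} a) Let $K\subseteq\Omega$ be a compact set containing $a$ outside which $q=\ell$, and let $K_1\subseteq\Omega$ be a closed $\delta_1$-neighborhood of $K$. For $\delta\le\delta_1$ we have $S_\delta q=S_\delta\ell=\ell$ outside $K_1$. The compact sets $K_1\cap\{S_\delta q\ge P\}$ decrease to the empty set as $\delta\downarrow0$. They are therefore empty for small $\delta$.
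\smallskip

b) Let $w_0\in\Sph$ and let $t<P(w_0)$ be real. We look for $q\in\Q_P$ with $q(w_0)\ge t$. If $w_0\notin\Omega$, take $q=\ell$. Assume then that $w_0\in\Omega$, and fix $t'$ with $t<t'<P(w_0)$.

The set $Z=\{P<p\}$ is a countable union of compact polar sets. By (F2), there is a function $v=c+U^\lambda\in\Q$ equal to $-\infty$ on $Z$. We choose $c$ so that $v<P$ everywhere. On the circle $[w,w_0]=\rho$, the triangle inequality gives
\[
U^\lambda(w)\ge\int\log\big|[z,w_0]-\rho\big|\,d\lambda(z),
\]
and the right side is finite for almost every $\rho$, by Fubini's theorem. So there is an open disk $B$ centered at $w_0$ such that $\overline B\subseteq\Omega\cap\{P>t'\}$ and $v$ is bounded below on $\partial B$.

Let $p'=p$ if $p\in\Q$, and let $p'$ be the constant $t'$ if $p\equiv+\infty$. In both cases $p'\in\Q$, $p'\le P$ outside $Z$, and $p'\ge t'$ on $\overline B$, by \eqref{Plep}. For $0<\eps<1$, the function
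\[
s=(1-\eps)\,p'+\eps\,v
\]
belongs to $\Q$ and satisfies $s<P$ everywhere. If $\eps$ is small, then $s>t$ on $\partial B$. Let $s_1=\max(s,t)$ in $B$ and $s_1=s$ elsewhere. By the gluing principle for subharmonic functions, $s_1\in\Q$, and we still have $s_1<P$. The set $\{s_1\ge\ell\}$ is compact and contained in $\Omega$. Therefore $q=\max(s_1,\ell)\in\Q_P$, and $q(w_0)\ge t$.

By a), we may replace $q$ by the larger continuous function $S_\delta q$. Thus, for each rational $t$, the set $\{P>t\}$ is the union of the open sets $\{q>t\}$, where $q\in\Q_P$ is continuous and real-valued. Countably many of them suffice, and taking successive maxima gives $(q_j)$. \qed
\medskip

For a disk $f$ in $\C^2\setminus\{0\}$ with $f(0)=x_a$, the formulas of Section~2 remain valid at $r=1$. We write $p_f=P_f(1,\cdot)$, so that
\begin{equation}\label{pf}
p_f=\int_\T\log|f|\,dm+U^{m_{\Pi\circ f}},\qquad p_f\ge\ell,\qquad p_f=\ell\ \text{ outside }\Pi f(\Db).
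\end{equation}
The next lemma turns weak convergence into uniform convergence. It is a uniform variant of the Boyd--Lawton limit formula for Mahler measures \cite{Lawton}.

\begin{lemma}\label{unif}
Let $h$ be a disk in $\C^2\setminus\{0\}$ with $h(0)=x_a$, and let $\delta>0$. Let $b$ be the Laurent polynomial equal to $\delta h^\perp$ on $\T$, and $g_M=h+z^Mb$. Then $p_{g_M}\to S_\delta p_h$ uniformly on $\Sph$.
\end{lemma}

\noindent{\bf Proof.} For $|y|=1$, put $\alpha=h\wedge y$ and $\beta=b\wedge y$. By \eqref{smooth} and \eqref{pf}, we have to prove that
\begin{equation}\label{mahler}
\int_\T\log|\alpha+z^M\beta|\,dm\longrightarrow\int_\T\log\max(|\alpha|,|\beta|)\,dm
\end{equation}
uniformly in $y$. On $\T$ we have $|\alpha|^2+\delta^{-2}|\beta|^2=|h|^2$. So there is a constant $C$, independent of $y$, such that $1/C\le\max(|\alpha|,|\beta|)\le C$ on $\T$ and $\alpha,\beta$ are $C$-Lipschitz for arc length.

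Let $t\le1/(2C)$ and $E=\{z\in\T\,;\ |\alpha+z^M\beta|<t\}$. On $E$ we have $|\beta|\ge1/(2C)$. If two points of $E$ are at arc distance $s\le\pi/M$, and $M\ge4\pi C^2$, then
\[
2t\ge\frac1{2C}\,|e^{iMs}-1|-2Cs\ge\Big(\frac M{\pi C}-2C\Big)s\ge\frac{Ms}{2\pi C}\,.
\]
Cutting $\T$ into $2M$ equal arcs, we obtain $m(E)\le4Ct$. Hence the functions $\log|\alpha+z^M\beta|$, for all $y$ and all large $M$, are uniformly integrable.

The distribution of $(z,z^M)$ tends to the Haar measure of $\T^2$. Therefore, along any sequence with $M\to\infty$ and $y\to y'$, the left side of \eqref{mahler} tends to the right side evaluated at $y'$. The right side is continuous in $y$, so the convergence is uniform. \qed
\medskip

A disk $f$ in $\Pi^{-1}(\Omega)$ with $f(0)=x_a$ is called \emph{admissible} if $p_f<P$ on $\Omega$. By \eqref{pf}, we then have $p_f\in\Q_P$. The constant disk $x_a$ is admissible.

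\begin{lemma}\label{step}
Let $f$ be admissible, $q\in\Q_P$ and $\eps>0$. Then $f$ is a locally uniform limit in $\D$ of non-degenerate admissible disks $g$ such that $p_g>q-\eps$ on $\Sph$.
\end{lemma}

\noindent{\bf Proof.} Replacing $q$ by $\max(q,p_f)$, we may assume that $q\ge p_f$. Write $q=c+U^\nu$ and $p_f=c_0+U^{\nu_0}$. Choose an open set $W\supseteq\Pi f(\Db)$, with $\overline W\subseteq\Omega$, such that $q=\ell$ outside a compact subset of $W$. On a component of $W$ which does not contain $a$, the function $q-\ell$ is non-negative, subharmonic and compactly supported, hence zero. So we may take $W$ connected. The measures $\nu$, $\nu_0$ and the integrable function $q-p_f$ have compact support in $W$.
\smallskip

1) \emph{Weak approximation.} Let $V=\Pi^{-1}(W)$. For $t\in\R$ and $\psi\in C(\Sph)$ real, put
\[
\chi(x)=t\log|x|+\psi(\Pi x)\quad(x\in V),\qquad L(\chi)=tc+\nu(\psi).
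\]
We check \eqref{dom}. We may assume that $\hat\chi\not\equiv-\infty$. Since $V$ is invariant under multiplication by non-zero scalars, $\hat\chi(x)=t\log|x|+u(\Pi x)$ for some function $u\le\psi$ on $W$. This function is locally integrable, and
\begin{equation}\label{tsub}
\tfrac1{2\pi}\Delta u+t\sigma\ge0\quad\text{in }W.
\end{equation}
Let $\varrho$ be a smooth radial probability measure supported in $\D$, and put
\[
u_\delta(\Pi y)=\int\hat\chi(y+\delta\zeta y^\perp)\,d\varrho(\zeta),\qquad|y|=1.
\]
Up to an additive constant which is $O(\delta^2)$, this is the average of $u$ against a smooth rotation-invariant kernel on the sphere. Such an average commutes with the spherical Laplacian. Hence, near any given compact subset of $W$ and for small $\delta$, the function $u_\delta$ is smooth, satisfies \eqref{tsub}, and $u\le u_\delta\le\psi+o(1)$. Since $q\ge p_f$, the formulas following \eqref{riesz} give
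\[
\nu(u_\delta)-\nu_0(u_\delta)=\frac1{2\pi}\int(q-p_f)\,\Delta u_\delta\ge-t\int(q-p_f)\,d\sigma=-t(c-c_0).
\]
Letting $\delta\to0$, we get $m_f(\hat\chi)=tc_0+\nu_0(u)\le tc+\nu(\psi)$, which is \eqref{dom}.

Apply Theorem~\ref{rel}, with $\psi$ in the span of a countable dense subset of $C(\Sph)$. We obtain disks $h_k$ in $V$, with $h_k(0)=x_a$ and $h_k\to f$, such that $p_{h_k}=c_k+U^{\nu_k}$, where $c_k\to c$ and $\nu_k\to\nu$ weakly.
\smallskip

2) \emph{Uniform approximation.} Fix $\delta$ so small that $S_\delta q\in\Q_P$ and that the closed $\delta$-neighborhood $K$ of $\overline W$ lies in $\Omega$. By \eqref{smooth}, $S_\delta p_{h_k}\to S_\delta q$ uniformly.

For $z\in\T$, the set $\Pi\big(h_k(z)+\delta\,\Db\,h_k(z)^\perp\big)$ lies in the interior of $K$. We apply Lemmas~\ref{spin} and \ref{unif} to each $h_k$, with an exponent large enough. This gives disks $g_k$ in $\Pi^{-1}(\operatorname{int}K)$ such that $g_k(0)=x_a$, $g_k\to f$ locally uniformly in $\D$, and
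\[
p_{g_k}\longrightarrow S_\delta q\quad\text{uniformly on }\Sph.
\]
The function $P-S_\delta q$ is lower semicontinuous and positive on the compact set $K$, so $p_{g_k}<P$ on $K$ for large $k$. On $\Omega\setminus K$ we have $p_{g_k}=\ell<P$. Thus $g_k$ is admissible. Finally, $p_{g_k}>S_\delta q-\eps\ge q-\eps$ for large $k$. In particular $p_{g_k}$ is finite everywhere, so $g_k$ is non-degenerate. \qed
\medskip

\noindent{\bf Proof of Theorem~\ref{suff}.} Let $X$ be the closure of the set of admissible disks in the Fr\'echet space of holomorphic maps $\D\to\C^2$. It is a non-empty complete metric space. Let $(q_j)$ be given by Lemma~\ref{below}. Let $X_j$ be the set of non-degenerate $f\in X$ for which there is $r\in(1-1/j,1)$ such that
\[
f\ \text{has no zero in }r\Db\qquad\text{and}\qquad P_f(r,\cdot)>q_j-1/j\ \text{ on }\Sph.
\]
By \eqref{cont}, $X_j$ is open in $X$. It is dense by Lemma~\ref{step}, because $P_g(r,\cdot)\to p_g$ uniformly as $r\to1$ when $g$ is a non-degenerate disk.

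By Baire's theorem, there is $f\in\bigcap_jX_j$. This map has no zero in $\D$. So $\phi=\Pi\circ f$ is a non-constant meromorphic function with $\phi(0)=a$, and $P_\phi\ge\lim q_j=P$. On the other hand, $f$ is a limit of admissible disks $f_k$, and \eqref{cont} gives, for all $r$ and $w$,
\[
P_f(r,w)=\lim_kP_{f_k}(r,w)\le\limsup_kp_{f_k}(w)\le P(w).
\]
Hence $P_\phi=P$. \qed
\medskip

\noindent{\bf Proof of Theorem~\ref{mero}.} Necessity follows from Theorem~\ref{nec} and \eqref{Plep}, since $p-\ell$ is subharmonic outside $a$ when $p\in\Q$.

Conversely, put $P=N+\ell$ outside $a$, and $P(a)=\liminf_{w\to a}P(w)$. Then (A) holds, and so does (B) if $N=+\infty$ q.e. In the other case, let $s$ be the subharmonic function equal to $N$ q.e. The function $s+\ell$ is bounded above almost everywhere, hence everywhere by the sub-mean inequality. Its singularity at $a$ is thus removable, and it extends to an element of $\Q$. So (B) holds again, and Theorem~\ref{suff} applies. \qed
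\medskip

\noindent{\bf Proof of Theorem~\ref{self}.} Note that $G_a+\ell$ is bounded on $\D\setminus\{a\}$. Necessity therefore follows from Theorem~\ref{mero} and Littlewood's inequality $N_\phi\le G_a$ (see \cite{Shap}).

Conversely, the subharmonic function $s$ of (ii) satisfies $0\le s\le G_a$ almost everywhere, hence everywhere. Its extension by $0$ is then subharmonic on $\Sph\setminus\{a\}$. So Theorem~\ref{mero} applies to the extension of $N$ by $0$. The resulting function takes no value outside $\D$, since its counting function vanishes there. \qed

\section{Prescribing the pull-back measure in several variables}

In this section $\Omega$ is a bounded open subset of $\C^n$, $a\in\Omega$, and integrals of $\Delta u$ are taken for Lebesgue measure. Let $\nu$ and $\nu'$ be probability measures with compact support in $\Omega$. We write $\nu\prec\nu'$ if there is a compact set $K\subseteq\Omega$, containing both supports, such that $\nu(u)\le\nu'(u)$ whenever $u$ is smooth and psh near $K$. Since $K$ can be enlarged, this relation is transitive and compatible with convex combinations.

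\begin{theorem}\label{exact}
Let $\mu_0,\mu_1,\dots$ be probability measures with bounded densities and compact supports in $\Omega$, converging weakly to $\mu$, with $\delta_a\prec\mu_0\prec\mu_1\prec\cdots$. Assume that for each compact set $K\subseteq\Omega$ there are $i\ge1$, $c>0$ and a compact set $K'\subseteq\Omega$, containing $K$ and the supports of $\mu_0$ and $\mu_i$, such that
\begin{equation}\label{strict}
\mu_i(u)-\mu_0(u)\ge c\int_K\Delta u\qquad\text{for all $u$ smooth and psh near }K'.
\end{equation}
Then there is a holomorphic map $f\colon\D\to\Omega$ with $f(0)=a$, $m_f=\mu$ and
\begin{equation}\label{contr}
\sup_{r<1}\int_\T u\big(f(r\zeta)\big)\,dm(\zeta)\le\sup_j\mu_j(u)
\end{equation}
for every smooth psh function $u$ on $\Omega$. One can require equality in \eqref{contr} for any given countable family of such functions.
\end{theorem}

Put $\mu_{j,t}=(1-t)\mu_j+t\mu_0$ for $0<t<1$. A disk $f$ in $\Omega$ with $f(0)=a$ is called \emph{good} if $m_f\prec\mu_{j,t}$ for some $j$ and $t$. This relation persists when $j$ increases and $t$ decreases. The constant disk is good. We denote by $\varrho_\delta$ a smooth radial probability density supported in the ball of radius $\delta$.

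\begin{lemma}\label{good}
Let $f$ be a good disk with $m_f\prec\nu=\mu_{j,t}$. There are an open set $V\Subset\Omega$ and good disks $g_k$ in $V$ such that $g_k\to f$ locally uniformly in $\D$ and $m_{g_k}\to\nu$ weakly.
\end{lemma}

\noindent{\bf Proof.} Let $V\Subset\Omega$ contain $f(\Db)$ and the compact set given by the relation $m_f\prec\nu$. By mollification, $m_f(u)\le\nu(u)$ for every bounded psh function $u$ on $V$. Apply Theorem~\ref{rel} to the real polynomials on $\R^{2n}$, with $L=\nu$. We get disks $g_k$ in $V$ with $g_k(0)=a$, $g_k\to f$ and $m_{g_k}\to\nu$. It remains to show that they are good for large $k$.

Let $K\subseteq\Omega$ be a compact neighborhood of $\overline V$. Choose $i\ge j$, $c$ and $K'$ as in \eqref{strict}, with $K'$ large enough to serve also for the relation $\mu_j\prec\mu_i$. Let $u$ be smooth and psh near $K'$, and put $\|u\|=\int_K\Delta u$. Then
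\begin{equation}\label{gap}
\mu_{i,t/2}(u)-\nu(u)\ge\frac t2\big(\mu_i(u)-\mu_0(u)\big)\ge\frac{ct}2\,\|u\|.
\end{equation}

Let $2\delta<\operatorname{dist}(\overline V,\C^n\setminus K)$ and $u_\delta=u*\varrho_\delta$. Green's formula gives $u_\delta-u=\gamma_\delta*\Delta u$, where $\gamma_\delta\ge0$ is supported in the ball of radius $\delta$. Testing with $|x|^2$ shows that $\int\gamma_\delta\le\delta^2$. Since $\nu$ has a bounded density, we can fix $\delta$, independently of $u$, so that
\begin{equation}\label{moll}
\nu(u_\delta)\le\nu(u)+\frac{ct}4\,\|u\|.
\end{equation}

Let $v$ be real and smooth near $\overline V$, with complex Hessian $Hv$. Apply Green's formula in $\D$ to $v\circ g_k$ and to $|g_k-a|^2$. Comparing the two, we get
\[
|m_{g_k}(v)-v(a)|\le\sup_{\overline V}\|Hv\|\int_\T|g_k-a|^2\,dm\le(\operatorname{diam}\Omega)^2\sup_{\overline V}\|Hv\|.
\]
In the limit, the same bound holds for $|\nu(v)-v(a)|$. So the linear forms $Hv\mapsto m_{g_k}(v)-\nu(v)$ are well defined and uniformly bounded for the supremum norm on $\overline V$. They tend to $0$ pointwise, hence uniformly on totally bounded sets.

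As $u$ is psh, the entries of $Hu$ are bounded by $\Delta u$. Hence $Hu_\delta=(Hu)*\varrho_\delta$ and its first derivatives are bounded by $C_\delta\|u\|$ on the $\delta$-neighborhood of $\overline V$. By Ascoli's theorem, there is $k_0$, independent of $u$, such that $m_{g_k}(u_\delta)\le\nu(u_\delta)+\frac{ct}4\|u\|$ for $k\ge k_0$. With \eqref{moll} and \eqref{gap}, this yields
\[
m_{g_k}(u)\le m_{g_k}(u_\delta)\le\nu(u)+\frac{ct}2\,\|u\|\le\mu_{i,t/2}(u).
\]
Thus $g_k$ is good for $k\ge k_0$. \qed
\medskip

\noindent{\bf Proof of Theorem~\ref{exact}.} Let $X$ be the closure of the set of good disks for locally uniform convergence in $\D$. Write $f_r(z)=f(rz)$, and let $D$ be a metric for weak convergence of probability measures on $\overline\Omega$. Consider, for $k\ge1$, the sets
\[
\{f\in X\,;\ \exists\,r\in(1-1/k,1):\ f(r\Db)\subseteq\Omega,\ D(m_{f_r},\mu)<1/k\}.
\]
Consider also, for $u$ in the given countable family and rational $\beta<\sup_j\mu_j(u)$, the sets
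\[
\{f\in X\,;\ \exists\,r<1:\ f(r\Db)\subseteq\Omega,\ m_{f_r}(u)>\beta\}.
\]
All these sets are open in $X$. They are dense by Lemma~\ref{good}, used with $j$ large and $t$ small. Let $f$ belong to their intersection. Then $f(\D)\subseteq\Omega$, and $m_f=\mu$ because $m_{f_r}\to m_f$ as $r\to1$.

If $g$ is good and $u$ is smooth and psh on $\Omega$, then $m_{g_r}(u)\le m_g(u)\le\sup_j\mu_j(u)$. Letting $g\to f$ gives \eqref{contr}. The second family of sets gives the required equalities. \qed
\medskip

\noindent{\bf Proof of Theorem~\ref{harm}.} Exhaust $\Omega$ by smoothly bounded domains $\Omega_j$ with $a\in\Omega_0$ and $\overline{\Omega_j}\subseteq\Omega_{j+1}$. Let $\omega_j$ be the harmonic measure of $\Omega_j$ at $a$. Let $\Gamma_j$ be its Green function, extended by $0$ and normalized so that $\omega_j(u)-u(a)=\int\Gamma_j\,\Delta u$. Put $\mu_j=\omega_j*\varrho_{\eps_j}$, where $\eps_j\to0$ and $\eps_j<\operatorname{dist}(\Omega_j,\partial\Omega_{j+1})$. Both $\omega_j$ and $\mu_j$ tend weakly to the harmonic measure of $\Omega$.

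Let $u$ be smooth and psh near $\overline{\Omega_{j+1}}$, and let $h$ be the harmonic function on $\Omega_{j+1}$ with the same boundary values. Then
\[
u(a)\le\omega_j(u)\le\mu_j(u)\le\mu_j(h)=h(a)=\omega_{j+1}(u).
\]
So $\delta_a\prec\omega_j\prec\mu_j\prec\omega_{j+1}$. If $K\subseteq\Omega_i$ is compact and $i\ge2$, the maximum principle shows that the non-negative function $\Gamma_i-\Gamma_1$ has a positive lower bound on $K$. Hence \eqref{strict} follows from
\[
\mu_i(u)-\mu_0(u)\ge\omega_i(u)-\omega_1(u)=\int(\Gamma_i-\Gamma_1)\,\Delta u.
\]

With $\Gamma=\lim\Gamma_j$, we have $\|F\|_{H^2(\Omega)}^2=\sup_j\mu_j(|F|^2)=|F(a)|^2+4\int\Gamma\,|\partial F|^2$. In particular $H^2(\Omega)$ is separable. Apply Theorem~\ref{exact} to the functions $|F|^2$, with $F$ in a countable dense set. The map $F\mapsto F\circ f$ is then a contraction which preserves the norm on a dense set, so it is an isometry. \qed

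\section{Some consequences}

We begin with the masses of the singular factors of the Frostman shifts.

\begin{theorem}\label{defect}
Let $a\in\D$. A function $d\colon\D\to[0,\infty)$ is equal to $d_\theta$ for some inner function $\theta$ with $\theta(0)=a$ if and only if $d$ is upper semicontinuous, $d=0$ q.e., and $d\le G_a$.
\end{theorem}

\noindent{\bf Proof.} Let $p_a\in\Q$ be the function $P_\phi$ of an automorphism of $\D$ sending $0$ to $a$. It is continuous, and equals $\ell+G_a$ in $\D\setminus\{a\}$ and $\ell$ outside $\D$. Its measure in \eqref{riesz} is carried by $\T$. If $\phi$ is any non-constant self-map with $\phi(0)=a$, then $\log|1-\bar w\phi|$ is harmonic, and therefore
\[
p_a(w)-P_\phi(w)=-\lim_{r\to1}\int_\T\log\bigg|\frac{w-\phi(r\zeta)}{1-\bar w\phi(r\zeta)}\bigg|\,dm(\zeta),\qquad w\in\D.
\]
When $\phi$ is inner, the right side is $d_\phi(w)$. The conditions are thus necessary, by (A) and Frostman's theorem.

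Conversely, extend $d$ by $0$ outside $\D$. Since $0\le d\le G_a$, the extension is upper semicontinuous, and $P=p_a-d$ satisfies (A) and (B) with $p=p_a$. Let $\theta$ be given by Theorem~\ref{suff}. It maps $\D$ into $\D$, because $P=\ell$ outside $\D$. By Theorem~\ref{nec}, $m_\theta$ is carried by $\T$. So $\theta$ is inner, and $d_\theta=d$. \qed
\medskip

\noindent{\bf Proof of Theorem~\ref{frost}.} Necessity follows from Theorem~\ref{defect} and the open mapping theorem. Conversely, choose $a\in\D\setminus E$ and write $E=\bigcup_{j\ge2}K_j$ with $K_j$ compact. Put
\[
d=G_a\ \text{ on }F,\qquad d=\min(1,G_a)\sum_{j\ge2}2^{-j}\,{\mathbf 1}_{K_j}\ \text{ on }\D\setminus F.
\]
The series converges uniformly and $F$ is closed, so $d$ is upper semicontinuous. Moreover $d\le G_a$, $\{d>0\}=E$ and $\{d=G_a\}=F$. The inner function of Theorem~\ref{defect} has exceptional set $E$. Since $N_\theta=G_a-d$, the values it omits in $\D$ are those of $F$. \qed
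\medskip

Next we describe, for functions of unbounded characteristic, the values whose preimages satisfy the Blaschke condition.

\begin{theorem}
Let $E\subseteq\Sph$. There is a meromorphic function $\phi$ of unbounded characteristic in $\D$ such that
\[
E=\Big\{w\in\Sph\,;\ \sum_{\phi(z)=w}(1-|z|)<\infty\Big\}
\]
if and only if $E$ is a polar $F_\sigma$ set.
\end{theorem}

\noindent{\bf Proof.} By Jensen's formula, the set on the right is $\{P_\phi<\infty\}$, so Theorem~\ref{nec} gives necessity. Conversely, write $E=\bigcup_{j\ge1}K_j$ with $K_j$ compact. Apply Theorem~\ref{suff} to $P(w)=\inf\{j\,;\ w\in K_j\}$, with $\inf\emptyset=+\infty$. \qed
\medskip

If one forgets the polar set, Theorem~\ref{suff} also describes boundary distributions. For Hardy functions this is the problem solved in \cite{FLZ}. For the whole class of functions of bounded characteristic, the answer is as follows.

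\begin{theorem}
A probability measure $\mu$ on $\Sph$ is the pull-back measure of a non-constant meromorphic function of bounded characteristic in $\D$ if and only if $U^\mu$ is bounded and its points of discontinuity form a polar set.
\end{theorem}

\noindent{\bf Proof.} If $\mu=m_\phi$, then $p=T_\phi+U^\mu$ majorizes $P_\phi$, so $U^\mu$ is bounded. At each point where $p=P_\phi$, hence q.e., $p$ is lower semicontinuous as well as upper semicontinuous.

Conversely, let $U_*$ be the lower semicontinuous regularization of $U^\mu$; it equals $U^\mu$ q.e. Choose $c$ so that $P=c+U_*\ge0$. Then $P$ satisfies (A) and (B), for any $a$, and Theorem~\ref{suff} gives $\phi$ with $P_\phi=P$. By Theorem~\ref{nec}, $T_\phi<\infty$ and $T_\phi+U^{m_\phi}=c+U^\mu$ q.e. Taking Laplacians, we get $m_\phi=\mu$. \qed

\end{document}
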